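\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf E}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Arg}{\operatorname{Arg}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\HH}{\mathbb H}
\newcommand{\Cp}{\mathbb C^+}
\newcommand{\bR}{\mathbf R}
\newcommand{\bW}{\mathbf W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\Ens}{\mathfrak E}
\newcommand{\hn}{\widehat\nu}

\begin{document}
\title{Optimal bounds for convergence of expected spectral distributions\\
for sparse random matrices of constant mean degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
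\maketitle

\begin{abstract}
We prove that the expected spectral distribution function of the Erd\H os--R\'enyi graph $G(n,d/n)$, with $d$ a large constant, is within $O(n^{-1})$ of its limit. The bound is uniform in the bulk of the spectrum, where the limit has a dense set of atoms, and its order cannot be improved. The upper bound holds as well for independent, identically distributed edge weights with a finite second moment.
\end{abstract}

\section{Introduction}
Let $w$ be a real random variable with $\E w^2=1$. Its mean need not vanish. For $n\ge d$ let $A_{jl}$, $w_{jl}$, $1\le j<l\le n$, be independent, where $A_{jl}$ is Bernoulli with mean $d/n$ and $w_{jl}$ is a copy of $w$. Put
\[
X_{jl}=X_{lj}=\sqrt{n/d}\,A_{jl}w_{jl},\qquad X_{jj}=0,\qquad \bW=\frac1{\sqrt n}(X_{jl})_{j,l=1}^n .
\]
For $w=1$, $\sqrt d\,\bW$ is the adjacency matrix of $G(n,d/n)$. Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\bW$, let $\mathcal F_n(x)=\frac1n\operatorname{card}\{j:\lambda_j\le x\}$, and let $F_n=\E\mathcal F_n$.

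For Wigner matrices with bounded moments of some order greater than $4$, G\"otze and Tikhomirov \cite{GT} proved that $\sup_x|F_n(x)-G(x)|\le Cn^{-1}$, where $G$ is the semi-circular distribution function; see also \cite{GT0,GNTT}. In our ensemble, with $d$ fixed, no moment of $X_{jl}$ of order greater than $2$ is bounded. Lindeberg's condition fails, and the limit is different. The functions $F_n$ converge weakly to the expected spectral distribution function $G_d$ of the weighted Poisson Galton--Watson tree \cite{KSV,BL}. Its Stieltjes transform is $\E g$, where $g$ solves the cavity equation
\begin{equation}\label{cavity}
g\overset{\rm law}=-\Big(z+\frac1d\sum_{a=1}^Dw_a^2g_a\Big)^{-1},\qquad D\sim\operatorname{Poisson}(d),
\end{equation}
with independent copies $g_a$ of $g$ and $w_a$ of $w$. (Convergence for unbounded weights follows by truncation and the rank inequality.) Moreover $G_d\to G$ as $d\to\infty$. For $w=1$ the law $G_d$ has a dense set of atoms \cite{Salez}, and for large $d$ it has an absolutely continuous part too \cite{AB}.

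We show that the rate $n^{-1}$ persists in this situation. For $0<\varkappa\le1$ let
\[
\Delta_n(\varkappa)=\sup_{|x|\le2-\varkappa}|F_n(x)-G_d(x)|.
\]

\begin{thm}\label{main}
There exist an absolute constant $K$ and a constant $d_0$, depending on $\varkappa$ and the law of $w$ only, such that for all $n\ge d\ge d_0$
\begin{equation}
\Delta_n(\varkappa)\le d^Kn^{-1}.
\end{equation}
\end{thm}

\begin{thm}\label{lower}
Let $w=1$. There is an absolute constant $c>0$ such that $\liminf_{n\to\infty}n\Delta_n(1)\ge c\sqrt d$ for all sufficiently large $d$.
\end{thm}

\begin{cor}\label{cormain}
Under the conditions of Theorem \ref{main}, for every interval $I\subset(-2+\varkappa,2-\varkappa)$, possibly a single point,
\[
\Big|\E\operatorname{card}\{j:\lambda_j\in I\}-n\int_IdG_d\Big|\le2d^K .
\]
Furthermore, for $|x|\le2-\varkappa$ and $y>0$,
\[
\Pr\{|\mathcal F_n(x)-G_d(x)|>d^Kn^{-1}+yn^{-1/2}\}\le2e^{-2y^2}.
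\]
\end{cor}
The second claim follows from Theorem \ref{main} and the bounded differences inequality, since by interlacing one row changes $n\mathcal F_n(x)$ by at most one. By the first claim, the cavity equation gives the expected multiplicity of every bulk eigenvalue with a bounded error. In particular, for large $d$ the formula of \cite{BLS} for the rank of $G(n,d/n)$ holds in expectation with error $O(1)$.

For constant $d$ and $w=1$, pointwise convergence of $F_n$ follows from \cite{ATV}. We know of no published bound for $\Delta_n$ by any negative power of $n$. The local laws of \cite{EKYY,HK} need $d$ to exceed a power of $\log n$, and the energy-averaged law of \cite{BCHHK} needs $d\to\infty$. For random regular graphs, whose limit law has an explicit bounded density, the rate $n^{-1+o(1)}$ follows from \cite{HMY}. Corrections of order $1/n$ to the cavity method have been computed heuristically in \cite{FLM,MPL}. Our results do not cover small $d$ or the spectral edges, and we have not optimized $K$.

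Because of the atoms, the usual smoothing at distance $v\sim n^{-1}$ from the real line causes an error that does not tend to zero. We use a different regularization. Fix $|u|\le2-\varkappa$ and put
\[
s=\tfrac12\big(-u+i\sqrt{4-u^2}\big),\qquad \zeta=s/d,\qquad z=u+iv,\quad 0<v\le1/d .
\]
Then $|s|=1$, $u+s=-1/s$ and $\im s\ge h:=\frac12\sqrt\varkappa$. No bound below depends on $v$.

Define an ensemble $\Ens(N,p,\delta)$ on $N$ vertices as follows. Each pair of vertices receives a Poisson$(p)$ number of edges, with weights distributed as $w$, and $W_{jl}$ is $d^{-1/2}$ times the sum of these weights. Each vertex $j$ receives a Poisson$(\delta)$ number $\gamma_j$ of \emph{absorbers}. All choices are independent. Let
\[
\bR=(\bW-z-\zeta\Gamma)^{-1},\qquad \Gamma=\diag(\gamma_1,\dots,\gamma_N),
\]
and let $\bR_{[2]}$ be the upper left $2\times2$ block of $\bR$. Denote by $\HH_q$ the set of complex symmetric $q\times q$ matrices with positive definite imaginary part. Recall that a real function on $\HH_q$ is pluriharmonic if it is the real part of a holomorphic function. In Section \ref{final} we reduce Theorem \ref{main} to the following statement.

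\begin{thm}\label{tech}
Let $0\le t<1$, and let $\E_n$ refer to $\Ens(n,td/n,(1-t)d)$. For every pluriharmonic $\chi:\HH_2\to[-1,1]$ and all $n'\ge n\ge d\ge d_0$,
\[
|\E_n\chi(\bR_{[2]})-\E_{n'}\chi(\bR_{[2]})|\le d^K\Big(\frac1n+\frac1{(n(1-t))^{3/2}}\Big).
\]
\end{thm}

The key ingredient is that the resolvent, restricted to the absorbers, is an affine function of a contraction, and that the neighbours of a vertex may be viewed as a random sample of absorbers. This bounds the off-diagonal entries relative to $\sqrt{\im R_{jj}\im R_{ll}}$, and no moment of $R_{jj}$ is needed (Theorem \ref{third}). With $k$ absorbers, estimating absolute values would give an error of order $1/k$, and hence an extra factor $\log n$ in Theorem \ref{main}. We show that the terms of first and second order cancel (Lemma \ref{mono}).

Several ideas are borrowed. Trading edges for external fields goes back to \cite{FL}, and a related flow is used in \cite{HK}. Perturbing a few random coordinates resembles the pinning of \cite{CEGHR}. The contraction is the scattering matrix of an open system, as in \cite{FS}. Hyperbolic geometry was applied to Green functions in \cite{FHS}, and randomly sampled resolvent blocks appear in \cite{BCHHK}. Identity \eqref{secant} is an infinite-dimensional form of the representation $\Lambda_n=T_n/(z+s+m_n)$ used in \cite{GT}.

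\section{Estimation of diagonal resolvent entries}\label{diagonal}
The constants $C,c$ may depend on $\varkappa$ and the law of $w$. The symbol $o(1)$ refers to $d\to\infty$ and is uniform in all other parameters. We write $a\lesssim b$, or $a=O_d(b)$, if $|a|\le d^Kb$ with an absolute $K$ for all $d\ge d_0$.

In Sections \ref{diagonal} and \ref{offdiagonal} we consider any ensemble $\Ens(N,p,\delta)$ with $\delta>0$ and
\begin{equation}\label{adm}
|Np+\delta-d|\le1,
\end{equation}
and we put
\[
\lambda=Np,\qquad k=N\delta,\qquad \eps=k^{-3/2}+N^{-1}.
\]
We assume that $k\ge d^{K_0}$ for a large absolute $K_0$, since otherwise the claimed bounds are trivial. Then $N$ is large and $p\lesssim1/N$. For a Poisson process $\mathbb S$ with intensity $m$ we use Mecke's formula $\E\sum_{a\in\mathbb S}F(a,\mathbb S\setminus a)=\int\E F(a,\mathbb S)\,dm(a)$, its version for pairs, and the formula for the derivative of $\E F(\mathbb S)$ with respect to $m$; see \cite{LP}.

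Let $j_a$ be the vertex carrying the absorber $a$. For a set $J$ of absorbers, remove $J$ and let $Z_J$ be the block $(R_{j_aj_b})_{a,b\in J}$ of the resulting resolvent. Call $J$ \emph{simple} if its vertices are distinct. Put $g_a=Z_{\{a\}}$ and
\[
\nu=\frac1N\sum_{j=1}^N\delta_{R_{jj}},\qquad \hn=\frac1k\sum_a\delta_{g_a}.
\]
The mass of $\hn$ exceeds $2$ with probability at most $e^{-ck}$. For a symmetric matrix $Z$ with diagonal entries in $\Cp$ let
\[
\rho(Z)=\min\Big\{1,\ \max_{a\ne b}\frac{|Z_{ab}|}{\sqrt{\im Z_{aa}\im Z_{bb}}}\Big\}.
\]
We say that $Z$ is \emph{$\theta$-close} to $Z^0\in\HH_q$ if $\|(\im Z^0)^{-1/2}(Z-Z^0)(\im Z^0)^{-1/2}\|\le\theta$.

Let $M=4/h$. Let $\eta$ equal $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and be linear in between. Define on $\Cp$
\begin{align*}
f_0(g)&=g\,\eta(|g|/M),\\
f_1(g)&=d^{21}\big(1-\eta(|g|/M)\big)+d^{19}\eta(|g|/M)\,\eta(d^{41}\im g),
\end{align*}
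and for a finite measure $\mu$ put
\[
\cN(\mu)=\max\{1000h^{-1}|\mu(f_0)-s|,\ \mu(f_1)\}.
\]
An absorber $a$ is \emph{tame} if $|g_a|\le2M$ and $\im g_a\ge d^{-41}$. If it is not tame, then $f_1(g_a)\ge d^{19}$. The deterministic facts that we need are Lemmas \ref{schwarz} and \ref{scatt} of the Appendix. The latter introduces numbers $\tau(P,Q)$ which measure the coupling between sets of absorbers.

\begin{thm}\label{weak}
We have $\Pr\{\cN(\hn)\ge4\}\lesssim k^{-2}+N^{-1}$.
\end{thm}

The proof needs two lemmas. By a \emph{sample} we mean either a Poisson process or a set obtained by keeping the points of a finite family independently.

\begin{lem}\label{sum}
Let $\mu$ have mass at most $2$ and $\cN(\mu)\le10$. Let $t\ge0$ satisfy $|td+\delta-d|\le2$. Take a sample $(g_a)$ with mean measure $td\mu$, copies $w_a$ of $w$, and $\gamma\sim\operatorname{Poisson}(\delta)$, all independent, and put
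\begin{equation}\label{Xi}
\Xi_\mu=z+\zeta\gamma+\frac1d\sum_aw_a^2g_a,\qquad \sigma(\mu)=\frac s{1-ts(\mu(f_0)-s)}.
\end{equation}
Then
\begin{gather}
\Pr\{\im\Xi_\mu<h/2\}\le e^{-cd},\qquad \E\min\{1,|\Xi_\mu^{-1}+\sigma(\mu)|\}=o(1),\label{sum1}\\
|\sigma(\mu)-s|\le h/25,\qquad |\mu(f_0)-\sigma(\mu)|\ge\tfrac h2|\mu(f_0)-s|.\label{sum2}
\end{gather}
\end{lem}
\begin{proof}
Put $y=\mu(f_0)-s$, so that $|y|\le h/100$; also $t\le2$. Choose $L$ with $\E\min(w^2,L)\ge0.9$. We have
\[
d\im\Xi_\mu\ge h\gamma+\sum_a\min(w_a^2,L)\im f_0(g_a).
\]
The right side has bounded nonnegative contributions and mean at least $3hd/4$. Chernoff's bound gives the first claim.

Except with probability $Cd^{-20}$, all $g_a$ lie in $\{|g|\le2M\}$, where $|g-f_0(g)|\le2Md^{-21}f_1(g)$. So we may replace $g_a$ by $f_0(g_a)$ in $\Xi_\mu$. The terms with $w_a^2>\sqrt d$ then contribute $o(1)$ in $L^1$, and the other terms have total variance $O(d^{-1/2})$. Hence $\Xi_\mu=-1/s+ty+o(1)$ in probability, which proves the second claim. Finally,
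\[
\sigma(\mu)-s=\frac{ts^2y}{1-tsy},\qquad \mu(f_0)-\sigma(\mu)=y\,\frac{1-ts^2-tsy}{1-tsy},
\]
and \eqref{sum2} follows from
\begin{equation}\label{gap}
|1-ts^2|=|\bar s-ts|\ge(1+t)h.\qedhere
\end{equation}
\end{proof}

\begin{lem}\label{annulus}
We have $\Pr\{2\le\cN(\hn)\le5\}\lesssim k^{-2}$.
\end{lem}
\begin{proof}
Delete the vertex $1$ with its absorbers, and replace each of its edges by an absorber at the other endpoint. Let $J$ be the set of these new absorbers. We obtain $\Ens'=\Ens(N-1,p,\delta+p)$, whose quantities we mark by primes. Given $\Ens'$, each absorber belongs to $J$ independently with probability $(N-1)p/k'$. Thus $(g_a)_{a\in J}$, computed in $\Ens'$, is a sample with mean measure $(N-1)p\,\hn'$. By Schur's formula,
\[
R_{11}=-1/\Xi,\qquad \Xi=z+\zeta\gamma_1+\frac1d\sum_{a,b\in J}w_aw_b(Z_J)_{ab}.
\]
We claim that if $\cN(\hn')\le10$ and $\hn'$ has mass at most $2$, then
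\begin{equation}\label{cond}
\E\{f_1(R_{11})\mid\Ens'\}=o(1),\qquad \E\{f_0(R_{11})\mid\Ens'\}=\sigma(\hn')+o(1).
\end{equation}
Indeed, $J$ contains two absorbers that are not tame with conditional probability at most $Cd^{-36}$. Otherwise every pair in $J$ has a tame member. By Lemma \ref{scatt}(a), the sum of $\tau(a,b)^2$ over such pairs has conditional mean $O_d(1/k)$. Since $k\ge d^{K_0}$, Lemmas \ref{scatt}(b), \ref{schwarz}(a) and \ref{sum} show that, except with probability $Cd^{-36}$, $\Xi$ is $d^{-1}$-close to $\Xi_{\hn'}$ and $|R_{11}|\le M$. Outside a further event of probability $Cd^{-20}$ we have $|g_a|\le2M$ for all $a\in J$ and $\gamma_1+\sum w_a^2\le d^{21}$. Then $|\Xi|\le Cd^{20}$, so $\im R_{11}\ge cd^{-40}$ and $f_1(R_{11})=0$. Therefore the first expectation in \eqref{cond} is at most $Cd^{21-36}+Cd^{19-20}$. The second relation follows from \eqref{sum1}.

Let $V=(\hn(f_0),\hn(f_1))$, and let $V^+$ be its value after an absorber is added at the vertex $1$. By Lemma \ref{scatt}(d) and $|k-k'|\le d+1$,
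\[
\E|V^+-V|^2+\E|V'-V|^2\lesssim k^{-2}.
\]
Let $\vartheta=\vartheta(V)\in[0,1]$ be a Lipschitz function of $\cN(\hn)$ which equals $1$ on $[2,5]$ and vanishes off $(1,6)$. Let $\Theta=\vartheta^2\varphi$, where $\varphi$ is a bounded Lipschitz function of $V$. Then
\[
|\Theta(V')-\Theta(V)|\le C\big(\vartheta(V)|V'-V|+|V'-V|^2\big).
\]
So in expectations we may exchange the arguments $V,V^+,V'$ of $\Theta$ at the cost $O_d(\mathcal E)$, where $\mathcal E=k^{-1}\E^{1/2}\vartheta^2+k^{-2}$. By Mecke's formula, for $i=0,1$,
\[
\E\,\hn(f_i)\Theta(V)=\E f_i(R_{11})\Theta(V^+)=\E f_i(R_{11})\Theta(V')+O_d(\mathcal E).
\]
Insert \eqref{cond} and return from $V'$ to $V$. Take $\varphi=1$ for $i=1$. For $i=0$ take $\varphi=\overline{\hn(f_0)-\sigma(\hn)}$ on the support of $\vartheta$. We get
\[
\E\,\vartheta^2\big(\hn(f_1)+|\hn(f_0)-\sigma(\hn)|^2\big)\le o(1)\,\E\vartheta^2+O_d(\mathcal E).
\]
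By \eqref{sum2}, the bracket is at least $c$ where $\vartheta>0$. Hence $\E\vartheta^2\lesssim\mathcal E$, which implies $\E\vartheta^2\lesssim k^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}]
The ensembles $\Ens(N,rp,\delta+(1-r)\lambda)$, $0\le r\le1$, satisfy \eqref{adm}, and their mean number of absorbers is $k_r=k+(1-r)N\lambda$. Let $H(r)$ be the expectation of $\min\{1,(\cN(\hn)-3)_+\}$. Its derivative has three parts: the addition of edges, the removal of absorbers, and the change of the normalization $1/k_r$. The first two have total rates at most $N\lambda$, and by Lemma \ref{scatt}(d) each operation changes $\cN(\hn)$ by $O_d(1/k_r)$. All three parts vanish unless $2\le\cN(\hn)\le5$. Lemma \ref{annulus} gives $|H'(r)|\lesssim N\lambda k_r^{-3}$, so $H(1)\le H(0)+O_d(k^{-2})$.

For $r=0$ there are no edges. Then $\E\hn$ is the law of $-1/(z+\zeta\gamma)$, where $\gamma$ is Poisson with mean $d+O(1)$, and so $\cN(\E\hn)=o(1)$. Since $V$ is an average of $N$ independent terms, Chebyshev's inequality gives $H(0)\lesssim1/N$.
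\end{proof}

\section{Estimation of moments of off-diagonal resolvent entries}\label{offdiagonal}
Write $\rho_{jl}=\min\{1,|R_{jl}|/\sqrt{\im R_{jj}\im R_{ll}}\}$. Note that $\rho_{jj}=1$.

\begin{thm}\label{third}
We have $\E\rho_{12}^3\lesssim\eps$.
\end{thm}
\begin{proof}
We derive a recursion for
\[
\mathfrak A=\E\rho_{12}^3,\qquad \mathfrak B=\E\rho_{12}^3\,\mathbb I\{\|\bR_{[2]}\|>M\}.
\]
Delete the vertices $1,2$ and replace their edges by sets $J_1,J_2$ of absorbers, as before. We obtain $\Ens'=\Ens(N-2,p,\delta+2p)$, which again satisfies \eqref{adm}. Given $\Ens'$, the absorbers are assigned to $J_1$, to $J_2$ or to neither independently, with probability $(N-2)p/k'$ for each $J_i$. Put $J=J_1\cup J_2$ and $D=|J|$.

By Theorem \ref{weak}, outside an event of probability $O_d(\eps)$, we have $\cN(\hn')\le4$, the mass of $\hn'$ is at most $2$, the set $J$ is simple, and there is no edge between $1$ and $2$. We work on this event. Then
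\[
\bR_{[2]}=-\Xi^{-1},\qquad \Xi=\diag(z+\zeta\gamma_1,z+\zeta\gamma_2)+X^TZ_JX,
\]
where $X_{ai}=d^{-1/2}w_a\mathbb I\{a\in J_i\}$. Lemma \ref{schwarz}(c) gives $\rho_{12}\le16\rho(\Xi)$, and $\rho(\Xi)=0$ if $D\le1$. For a simple pair $P$ write $\rho_P=\rho(Z_P)$. By Mecke's formula, for $F\ge0$,
\begin{equation}\label{pairs}
\E\sum_{P\subset J\text{ simple}}F(Z_P)\le Cd^2\,\E F(\bR'_{[2]}).
\end{equation}

Let $P\subset J$ be a pair with maximal $\rho_P$. Lemmas \ref{scatt}(b),(c) and \ref{schwarz}(a) give
\begin{equation}\label{crude}
\rho(\Xi)\le16D\rho_P ;
\end{equation}
this is trivial when the right side exceeds $1$. For a finer bound, partition $J$ into $P$ and singletons. Let $\tau_P$ be the largest coupling between two of the blocks, and let $\Xi^P$ be the value of $\Xi$ when $Z_J$ is replaced by $Z_P\oplus\diag(g_a)_{a\in J\setminus P}$. Let $\Omega_P$ be the event that all members of $J\setminus P$ are tame and
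\[
\im\Big(z+\zeta\gamma_i+\frac1d\sum_{a\in J_i\setminus P}w_a^2g_a\Big)\ge\frac h2,\qquad i=1,2.
\]
If $16D\tau_P\le1$, then $\Xi$ is $8D\tau_P$-close to $\Xi^P$. Together with \eqref{crude} this gives, in all cases,
\begin{equation}\label{fine}
\rho(\Xi)\le2\rho(\Xi^P)+16D\sqrt{\rho_P\tau_P}.
\end{equation}
On $\Omega_P$ the inequality $16D\tau_P\le1$ also implies $\im\Xi\ge h/4$, and hence $\|\bR_{[2]}\|\le M$. Thus on $\Omega_P\cap\{\|\bR_{[2]}\|>M\}$ we have $16D\tau_P>1$, and \eqref{fine} holds without its first term. Summing over all possible $P$, we get
\[
\mathfrak A\le C(\mathfrak T_1+\mathfrak T_2+\mathfrak T_3)+O_d(\eps),\qquad
\mathfrak B\le C(\mathfrak T_1+\mathfrak T_2)+O_d(\eps),
\]
where, with expectations restricted to the event above,
\[
\mathfrak T_1=\E\sum_P D^3\rho_P^3\,\mathbb I_{\Omega_P^c},\quad
\mathfrak T_2=\E\sum_P D^3(\rho_P\tau_P)^{3/2}\,\mathbb I_{\Omega_P},\quad
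\mathfrak T_3=\E\sum_P\rho(\Xi^P)^3 .
\]

Condition on $\Ens'$ and on $P\subset J$. Each $J_i\setminus P$ is still a sample, and removing the two atoms of $P$ changes $\cN(\hn')$ by less than $1$. By Lemma \ref{sum}, $\Omega_P^c$ has conditional probability at most $Cd^{-18}$. By Lemma \ref{scatt}(a), $\tau_P^2\mathbb I_{\Omega_P}$ has conditional mean $O_d(1/k)$. The conditional moments of $D/d$ are bounded. H\"older's inequality and \eqref{pairs} yield
\[
\mathfrak T_1\le Cd^{3-9+2}\,\mathfrak A',\qquad
\mathfrak T_2\le O_d(k^{-3/4})\sqrt{\mathfrak A'}\le d^{-4}\mathfrak A'+O_d(\eps).
\]
Let $P=\{a,b\}$. The off-diagonal entry of $\Xi^P$ is either $0$ or $w_aw_b(Z_P)_{ab}/d$, so $\rho(\Xi^P)\le\rho_P$. On $\Omega_P\cap\{\|Z_P\|\le M\}$ we have $|(Z_P)_{ab}|\le M\rho_P$ and $\im\Xi^P\ge h/2$. There, $\rho(\Xi^P)\le\rho_P\min\{1,C|w_aw_b|/d\}$. By dominated convergence,
\[
d^2\,\E\min\{1,C|w_aw_b|/d\}^3=o(1).
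\]
Hence $\mathfrak T_3\le\mathfrak T_1+o(1)\mathfrak A'+Cd^2\mathfrak B'$. Altogether,
\[
\mathfrak A\le o(1)\mathfrak A'+Cd^2\mathfrak B'+O_d(\eps),\qquad \mathfrak B\le Cd^{-4}\mathfrak A'+O_d(\eps),
\]
and therefore
\[
\mathfrak A+d^3\mathfrak B\le\tfrac12(\mathfrak A'+d^3\mathfrak B')+O_d(\eps).
\]
Iterate this $\lceil\log_2N\rceil$ times. The sum $Np+\delta$ does not change, while $N$ and $k$ stay above half of their initial values. Since $\mathfrak A,\mathfrak B\le1$, Theorem \ref{third} is proved.
\end{proof}

Let $\mathsf d(g,g')=|g-g'|/|g-\overline{g'}|\le1$ be the pseudo-hyperbolic metric on $\Cp$.

\begin{cor}\label{typical}
We have $\Pr\{\cN(\nu)>5\}\lesssim\eps$.
\end{cor}
\begin{proof}
Let $f$ be $\re f_0$, $\im f_0$ or $f_1$, and let $Y=\nu(f)-\hn(f)$. Let $Y_+$ be the value of $Y$ after an absorber is added at the vertex $1$. This changes $R_{jj}$ by $\zeta R_{j1}^2/(1-\zeta R_{11})$. Since $|1-\zeta g|\ge|\zeta|\im g$, the change is at most $\rho_{j1}^2$ in the metric $\mathsf d$. By Lemma \ref{scatt}(d),
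\[
|Y_+-Y|\lesssim Q:=\frac1k+\frac1N\sum_j\rho_{j1}^2\le2,
\]
and $\E Q^2\lesssim\eps$ by Theorem \ref{third}. Mecke's formula gives
\[
\E Y^4=\E f(R_{11})(Y^3-Y_+^3)\lesssim\E(QY^2+Q^3).
\]
Thus $\E Y^4\lesssim\eps$, and the claim follows from Theorem \ref{weak}.
\end{proof}

\section{Proof of Theorem \ref{tech}}
In this section $\lambda=Np=td$ and $\delta=(1-t)d$. Let $\cU$ be the convex set of probability measures $\mu$ on $\Cp$ with $\cN(\mu)\le10$, and let $\cW$ be the $L^1$ Wasserstein distance for the metric $\mathsf d$. A harmonic function bounded by $1$ is $C$-Lipschitz for $\mathsf d$.

A \emph{family of size $B$} is a map $\mu\mapsto a_\mu$ from $\cU$ to a Banach space such that $\|a_\mu\|\le B$ and $\|a_\mu-a_{\mu'}\|\le B\cW(\mu,\mu')$. We set $a_\mu=0$ for $\mu\notin\cU$.

Let $\Xi_\mu$ be given by \eqref{Xi} with a Poisson sample, and let $T\mu$ be the law of $-1/\Xi_\mu$. The map $T$ does not depend on $N$. Let $\cA_0$ be the space of bounded complex harmonic functions on $\Cp$. For $\ell=1,2$ let $\cA_\ell$ be the space of holomorphic functions with finite norm $\sup|a(g)|(\im g)^{\ell/2}$. With $\Phi(g)=-1/(\Xi_\mu+w^2g/d)$, define
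\begin{align*}
L_{0,\mu}a(g)&=\lambda\,\E\big[a(\Phi(g))-a(-1/\Xi_\mu)\big],\\
L_{\ell,\mu}a(g)&=\lambda\,\E\big[(-w\Phi(g)/\sqrt d)^\ell\,a(\Phi(g))\big],\qquad\ell=1,2.
\end{align*}
By Lemma \ref{stab}, $(I-L_{\ell,\mu})^{-1}$ is a family of operators on $\cA_\ell$ of size $O_d(1)$.

\subsection{Addition of a vertex}
Add a vertex $o$ with $\gamma\sim\operatorname{Poisson}(\delta)$ absorbers and $D\sim\operatorname{Poisson}(\lambda)$ edges. The edges have weights $w_a$ and go to independent uniform vertices $i_1,\dots,i_D$. We obtain $\Ens(N+1,p,\delta)$, which satisfies \eqref{adm}. We mark its quantities by $+$. With $x_a=w_a/\sqrt d$,
\begin{equation}\label{schur}
\begin{gathered}
R^+_{oo}=-\Big(z+\zeta\gamma+\sum_{a,b}x_ax_bR_{i_ai_b}\Big)^{-1},\\
R^+_{oj}=-R^+_{oo}\sum_ax_aR_{i_aj},\qquad R^+_{jl}=R_{jl}+\frac{R^+_{jo}R^+_{ol}}{R^+_{oo}}.
\end{gathered}
\end{equation}
The last formula gives $\mathsf d(R_{jj},R^+_{jj})\le(\rho^+_{jo})^2$. By Theorem \ref{third} and Corollary \ref{typical},
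\begin{equation}\label{W}
\E\,\cW(\nu,\nu^+)^{3/2}\lesssim\eps,\qquad \Pr\{\nu\notin\cU\text{ or }\nu^+\notin\cU\}\lesssim\eps .
\end{equation}

A \emph{sampled block of order $q$} is a matrix $Z=(R_{j_aj_b})_{a,b\le q}$, where now $j_1,\dots,j_q$ denote independent uniform vertices. Given $\bR$, its diagonal entries $g_1,\dots,g_q$ are independent with law $\nu$. Theorem \ref{third} gives
\begin{equation}\label{rhoZ}
\E\rho(Z)^3\lesssim q^2\eps .
\end{equation}
Two of the vertices coincide with probability at most $q^2/N$. In that case $\rho(Z)=1$, and we assign the value $0$ to functions defined on $\HH_q$ only.

Let $Z$ be the block on $j_1,\dots,j_q,i_1,\dots,i_D$. By \eqref{schur}, the block of $\bR^+$ on these vertices and $o$ is the inverse of
\[
\begin{pmatrix}Z^{-1}&x\\x^T&-z-\zeta\gamma\end{pmatrix},\qquad x=(0,\dots,0,x_1,\dots,x_D)^T .
\]
Hence the block of $\bR^+$ on $o,j_1,\dots,j_q$ is the image of $Z$ under a holomorphic map $\HH_{q+D}\to\HH_{q+1}$. This map takes diagonal matrices to diagonal matrices.

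\subsection{Estimation of the terms of first and second order}
Let $[ab]$ equal $Z_{ab}$ if $|Z_{ab}|^2<\im g_a\im g_b$, and $0$ otherwise. Up to relabelling, the monomials of degree one or two in the off-diagonal entries are
\begin{equation}\label{list}
[12][34],\qquad[13][23],\qquad[12]^2,\qquad[12].
\end{equation}
Suppose that the index $b$ occurs $\ell_b$ times in a monomial $\mathsf m$. A \emph{coefficient} of $\mathsf m$ is a holomorphic function $a(g_1,\dots,g_q)$ with finite norm $\sup|a|\prod_b(\im g_b)^{\ell_b/2}$.

\begin{lem}\label{mono}
Let $Z$ be a sampled block of order $q$. Let $\mathsf m$ be one of the monomials \eqref{list}, and let $a_\mu$ be a family of its coefficients of size $1$. Then
\[
|\E\,a_\nu(g_1,\dots,g_q)\,\mathsf m(Z)|\lesssim q\eps .
\]
\end{lem}
\begin{proof}
Integrating the variables absent from $\mathsf m$ with respect to $\mu$ multiplies the size by at most $Cq$. So we may assume that every index occurs in $\mathsf m$, and $q\le4$. We treat the monomials in the order \eqref{list}.

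Put $\ell=\ell_1$ and $b_\mu=(I-L_{\ell,\mu})^{-1}a_\mu$, where the operator acts on $g_1$. This is a family of coefficients of size $O_d(1)$. Let $\Psi_\mu=b_\mu\mathsf m$. Let $Z^{\rm I}$ and $Z^{\rm II}$ be the blocks of $\bR^+$ on $(j_1,j_2,\dots,j_q)$ and on $(o,j_2,\dots,j_q)$. By exchangeability,
\[
\E\Psi_{\nu^+}(Z^{\rm I})=\E\Psi_{\nu^+}(Z^{\rm II})+O_d(1/N).
\]
From now on $Z$ denotes the block of $\bR$ on $j_1,\dots,j_q,i_1,\dots,i_D$. By Lemma \ref{schwarz}(c), $\rho(Z^{\rm I})$ and $\rho(Z^{\rm II})$ are at most $8(q+D)\rho(Z)$. If $\nu,\nu^+\in\cU$, replacing $\nu^+$ by $\nu$ therefore changes $\Psi$ by $O_d\big((q+D)\rho(Z)\cW(\nu,\nu^+)\big)$. By \eqref{W}, \eqref{rhoZ} and H\"older's inequality,
\begin{equation}\label{EF}
\E F_\nu(Z)=O_d(\eps),\qquad\text{where }F_\mu(Z)=\Psi_\mu(Z^{\rm I})-\Psi_\mu(Z^{\rm II}).
\end{equation}

Fix $D,\gamma,w_1,\dots,w_D$. The functions $F_\mu$ form a family of size $O_d(1)$ in the supremum norm. They are holomorphic on $\{\rho(Z)<1/(8(q+D))\}$, since no truncation occurs there. Apply Lemma \ref{taylor}. The factors that it produces are polynomial in $D$, so they have mean $O_d(1)$. By \eqref{rhoZ} the cubic remainder contributes $O_d(\eps)$.

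By \eqref{schur}, the term of lowest order in $\Psi_\nu(Z^{\rm I})$ is $b_\nu\mathsf m$. The term of lowest order in $\Psi_\nu(Z^{\rm II})$ is obtained from $b_\nu\mathsf m$ by the substitutions
\[
g_1\mapsto g^0=-\Big(z+\zeta\gamma+\sum_ax_a^2g_{q+a}\Big)^{-1},\qquad [1c]\mapsto-g^0\sum_ax_a[q+a,c].
\]
Consider in it the terms in which all $\ell$ factors carry the same $a$. Given $\bR$, the other values $g_{q+a'}$ form a Poisson sample with mean measure $\lambda\nu$. By Mecke's formula, these terms have total expectation $\E(L_{\ell,\nu}b_\nu)\mathsf m$.

For the first two monomials in \eqref{list} there are no other terms of degree at most two. For $[12]^2$ there are the terms $[q+a,2][q+a',2]$ with $a\ne a'$, which are of the second type. For $[12]$ there are terms of degree two. In each case the additional terms belong to earlier types in \eqref{list}, so they contribute $O_d(\eps)$. Thus \eqref{EF} becomes $\E(b_\nu-L_{\ell,\nu}b_\nu)\mathsf m=O_d(\eps)$, which is the claim.
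\end{proof}

Lemma \ref{mono}, Lemma \ref{taylor} with $r=1/q$, and \eqref{rhoZ} give the following.

\begin{cor}\label{decouple}
Let $\chi_\mu$ be a family of size $1$ of bounded real pluriharmonic functions on $\HH_q$. For a sampled block $Z$ of order $q$,
\[
|\E\chi_\nu(Z)-\E\chi_\nu(\diag Z)|\lesssim q^9\eps .
\]
\end{cor}

\subsection{Estimation of $\nu-T\nu$}
\begin{lem}\label{stein}
Let $\phi_\mu(g)$ and $\dot\phi_\mu(g,g')$ be families of size $O_d(1)$ of bounded real functions, harmonic and pluriharmonic respectively. Assume that, for $\mu,\mu_1\in\cU$,
\begin{equation}\label{diff}
\Big\|\phi_{\mu_1}-\phi_\mu-\int\dot\phi_\mu(\cdot,g')\,d(\mu_1-\mu)(g')\Big\|\lesssim\cW(\mu,\mu_1)^2 .
\end{equation}
Then $|\E(\nu-T\nu)(\phi_\nu)|\lesssim\eps$.
\end{lem}
\begin{proof}
By exchangeability, $\E\phi_{\nu^+}(R^+_{oo})=\E\phi_{\nu^+}(R^+_{j_1j_1})$. Let $y$ be either $R^+_{oo}$ or $R^+_{j_1j_1}$. By \eqref{diff} and \eqref{W},
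\[
\E\phi_{\nu^+}(y)=\E\big[\phi_\nu(y)+\dot\phi_\nu(y,R^+_{j_2j_2})-\dot\phi_\nu(y,R_{j_2j_2})\big]+O_d(\eps).
\]
Given $D$, $\gamma$ and the weights, the bracket is a pluriharmonic function of the block of $\bR$ on $j_1,j_2,i_1,\dots,i_D$. By Corollary \ref{decouple} we may replace this block by its diagonal. Then the two terms with $\dot\phi_\nu$ cancel. Given $\bR$, the variable $y$ now has law $T\nu$ in the first case and law $\nu$ in the second.
\end{proof}

\subsection{Comparison of two dimensions}
Let $\nu$ and $\nu'$ belong to independent ensembles with $N=n$ and $N=n'$, and let $\eps$ refer to $N=n$. Let $\chi^0(g,g')$ be the symmetrization of $\chi(\diag(g,g'))$. By Corollary \ref{decouple},
\[
\E_n\chi(\bR_{[2]})-\E_{n'}\chi(\bR_{[2]})=\E(\nu-\nu')(\psi_{\nu,\nu'})+O_d(\eps),
\]
where $\psi_{\mu,\mu'}=\int\chi^0(\cdot,g')\,d(\mu+\mu')(g')$. By Corollary \ref{typical} we may restrict the expectation to $\nu,\nu'\in\cU$. For $\mu,\mu'\in\cU$ put
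\[
L_{\mu,\mu'}=\int_0^1L_{0,r\mu+(1-r)\mu'}\,dr,\qquad \phi_{\mu,\mu'}=(I-L_{\mu,\mu'})^{-1}\psi_{\mu,\mu'}.
\]
Differentiating with respect to the Poisson intensity gives $(T\mu-T\mu')(\phi)=(\mu-\mu')(L_{\mu,\mu'}\phi)$. Hence
\begin{equation}\label{secant}
(\nu-\nu')(\psi_{\nu,\nu'})=(\nu-T\nu)(\phi_{\nu,\nu'})-(\nu'-T\nu')(\phi_{\nu,\nu'}).
\end{equation}
We condition on $\nu'$ in the first term and on $\nu$ in the second. By symmetry, it remains to check that $\phi_\mu=\phi_{\mu,\mu'}$ satisfies the conditions of Lemma \ref{stein}, uniformly in $\mu'\in\cU$.

By Lemma \ref{stab} it is a family of size $O_d(1)$. Let $L^{g'}_{0,\mu}$ be defined as $L_{0,\mu}$, with $\Xi_\mu$ replaced by $\Xi_\mu+w'^2g'/d$ for another copy $w'$ of $w$. Put $\dot L_\mu(g')=\lambda\int_0^1rL^{g'}_{0,r\mu+(1-r)\mu'}\,dr$. The same differentiation formula gives
\[
L_{\mu_1,\mu'}-L_{\mu,\mu'}=\int_0^1\!\!\int\dot L_{\mu+y(\mu_1-\mu)}(g')\,d(\mu_1-\mu)(g')\,dy .
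\]
The function $(\dot L_\mu(g')\phi)(g)$ is pluriharmonic in $(g,g')$. By the coupling in the proof of Lemma \ref{stab}, it forms a family of size $O_d(\|\phi\|)$. So we may set $y=0$ in the integrand, with an error $O_d(\cW(\mu,\mu_1)^2)$. The resolvent identity now gives \eqref{diff} with
\[
\dot\phi_\mu(\cdot,g')=(I-L_{\mu,\mu'})^{-1}\big[\chi^0(\cdot,g')+\dot L_\mu(g')\phi_\mu\big].
\]
This is a family of size $O_d(1)$, and it is harmonic in each variable. The derivative $\partial_{g'}$ of the bracket is holomorphic in $g$, and the inverse operator preserves holomorphy. Hence $\dot\phi_\mu$ is pluriharmonic. Lemma \ref{stein} applies to both terms in \eqref{secant}, and Theorem \ref{tech} is proved.\qed

\section{Proofs of Theorems \ref{main} and \ref{lower}}\label{final}
\subsection{Proof of Theorem \ref{main}}
For $Z\in\HH_q$ let $\Arg Z=\im\Tr\log Z\in(0,\pi q)$. This is a pluriharmonic branch of $\arg\det Z$. Put $\mathbf M=z+\zeta\Gamma-\bW$, and let $\mathbf M^{(12)}$ be its minor without the first two rows and columns. Schur's formula gives
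\[
\Arg\mathbf M=\Arg\mathbf M^{(12)}+\Arg(-\bR_{[2]}^{-1}),
\]
because both sides are continuous branches which agree at $\mathbf M=iI$. Adding an edge between $1$ and $2$, or an absorber at $1$, adds to $-\bR_{[2]}^{-1}$ a matrix with nonnegative imaginary part and leaves $\mathbf M^{(12)}$ unchanged. The corresponding increments of $\pi^{-1}\Arg\mathbf M$, averaged over the weight, are therefore pluriharmonic functions $\chi_1,\chi_2$ of $\bR_{[2]}$. They are bounded by $2$ and do not depend on $n$.

Let $U_n(t)=(\pi n)^{-1}\E_n\Arg\mathbf M$, in the notation of Theorem \ref{tech}. Then
\[
U_n'(t)=\frac d2\Big(1-\frac1n\Big)\E_n\chi_1(\bR_{[2]})-d\,\E_n\chi_2(\bR_{[2]}),
\]
and $U_n(0)$ does not depend on $n$. For $n'\ge n$, Theorem \ref{tech} gives
\[
|U_n(1)-U_{n'}(1)|\lesssim\frac1n+\int_0^1\min\{1,(n(1-t))^{-3/2}\}\,dt\lesssim\frac1n .
\]

At $t=1$ there are no absorbers. The laws Poisson$(p)$ and Bernoulli$(p)$ are within $p^2$ in total variation. So $\Ens(n,d/n,0)$ can be coupled with the original matrix in such a way that the expected rank of the difference is at most $d^2$. By the rank inequality,
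\[
\Big|\lim_{v\to0}U_n(1)-1+\tfrac12\big(F_n(u)+F_n(u-)\big)\Big|\le d^2/n .
\]
Let $v\to0$ and then $n'\to\infty$. We get $|F_n(u)-G_d(u)|\lesssim1/n$ at all common continuity points with $|u|\le2-\varkappa$. Applying this with $\varkappa/2$ and using right continuity completes the proof.\qed

\subsection{Proof of Theorem \ref{lower}}
Fix an odd $f\in C_c^\infty(-1,1)$ with $\int f'dG>0$. Trees are bipartite, so $G_d$ is symmetric and $|\E\Tr f(\bW)|\le n\Delta_n(1)\|f'\|_1$. Let $\bW_0=\bW-\E\bW$. The matrices $\bW+(\sqrt d/n)I$ and $\bW_0$ differ by rank one. Hence
\[
\limsup_{n\to\infty}\Big|\E\Tr f(\bW)+\sqrt d\int f'dG_d-\E\Tr f(\bW_0)\Big|\le\|f'\|_1 .
\]
Since $G_d\to G$, it suffices to bound $2\E\Tr f(\bW_0)=\E\Tr f(\bW_0)-\E\Tr f(-\bW_0)$ uniformly in $n$ and $d$. By the Helffer--Sj\"ostrand formula with an extension of high order, this follows from
\begin{equation}\label{odd}
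|\E\Tr\log(z-\bW_0)-\E\Tr\log(z+\bW_0)|\le Cv^{-C},\qquad 0<v=\im z\le1,
\end{equation}
with an absolute $C$.

To prove \eqref{odd}, let $\mathbf H$ be obtained from $\bW_0$ by multiplying the entries by independent signs, symmetrically, each equal to $+1$ with probability $r$. Let $x$ be an independent copy of an off-diagonal entry of $\bW_0$. Then
\[
\frac{\partial}{\partial r}\E\Tr\log(z-\mathbf H)=\sum_{j<l}\E[\psi(b)-\psi(-b)],\qquad \psi(b)=\log\big((1+xb)^2-x^2ac\big).
\]
Here $Z=\left(\begin{smallmatrix}a&b\\b&c\end{smallmatrix}\right)$ is the block on $j,l$ of the resolvent of $\mathbf H$ with $H_{jl}$ set to zero. It lies in the convex set $\{\im Z\ge vZ^*Z\}$, which is invariant under $b\mapsto-b$. With $\varsigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ we have $\psi=\log\det(I+x\varsigma Z)$ and $(I+x\varsigma Z)^{-1}=I-x\varsigma(Z^{-1}+x\varsigma)^{-1}$. So on this set the determinant has modulus at least $v^2/4$. Taylor's formula gives
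\[
\psi(b)-\psi(-b)=4xb+\frac{4x^3abc}{1-x^2ac}+O(v^{-C}|x|^3|b|^2).
\]
The first term has mean zero. We have $\E|x|^3\le1/(n\sqrt d)$ and $\E|H_{jl}|\le2\sqrt d/n$. Thus in the other terms we may replace $Z$ by the block of $\bR=(\mathbf H-z)^{-1}$, at a total cost $Cv^{-C}$. Finally, $\sum_{j,l}|R_{jl}|^2\le nv^{-2}$, and the formula
\[
\frac a{1-x^2ac}=i\int_0^\infty e^{-iy/a}e^{iyx^2c}\,dy,\qquad \im(-1/a)\ge v,
\]
together with $\|\bR\|\le1/v$, shows that
\[
\Big|\sum_{j,l}\frac{R_{jj}R_{jl}R_{ll}}{1-x^2R_{jj}R_{ll}}\Big|\le nv^{-3}.
\]
The sum of the terms with $j=l$ satisfies the same bound. This proves \eqref{odd}.\qed

\section{Appendix}
\begin{lem}\label{schwarz}
{\rm(a)} Let $Z$ be $\theta$-close to $Z^0$, with $\theta\le1/2$. Then $\im Z\ge\frac12\im Z^0$ and $\rho(Z)\le2\rho(Z^0)+2\theta$. For real $X$ and $B\in\HH_{q'}$, the matrix $B+X^TZX$ is $\theta$-close to $B+X^TZ^0X$.

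{\rm(b)} If $f:\{|y|<r\}\to\HH_q$ is holomorphic and $r\ge2$, then $f(1)$ is $(4/r)$-close to $f(0)$.

{\rm(c)} If $\Phi:\HH_q\to\HH_{q'}$ is holomorphic and takes diagonal matrices to diagonal matrices, then $\rho(\Phi(Z))\le8q\rho(Z)$.
\end{lem}
\begin{proof}
The first two claims in (a) follow from the definition. The third holds because $X^T(\im Z^0)X\le\im(B+X^TZ^0X)$.

In (b) we may assume that $f(0)=iI$. The matrix $B=(f-iI)(f+iI)^{-1}$ is a contraction with $B(0)=0$, so $\|B(1)\|\le1/r$ by Schwarz's lemma. Now use $f-iI=2iB(I-B)^{-1}$.

In (c) we may assume that $8q\rho(Z)<1$. Apply (b) to $f(y)=\Phi(\diag Z+y(Z-\diag Z))$ with $r=1/(q\rho(Z))$, and then use (a).
\end{proof}

\begin{lem}\label{scatt}
Fix $\bW$ and the absorbers. There are numbers $\tau(P,Q)=\tau(Q,P)\ge0$, defined for disjoint simple sets of absorbers, with the following properties.

{\rm(a)} The sum of $\tau(a,P)^2$ over all tame $a\notin P$ is $O_d(|P|)$.

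{\rm(b)} Let $J$ be partitioned into simple sets $P$, and let $\tau$ be the largest coupling between two of them. If $16|J|\tau\le1$, then $Z_J$ is $8|J|\tau$-close to $\bigoplus Z_P$.

{\rm(c)} If $\rho(Z_{\{a,b\}})\le1/2$, then $\tau(a,b)\le\rho(Z_{\{a,b\}})$.

Furthermore:

{\rm(d)} For $i=0,1$, the function $f_i$ is $O_d(1)$-Lipschitz for $\mathsf d$. Adding an edge or an absorber changes $\sum_af_i(g_a)$ by $O_d(1)$.
\end{lem}
\begin{proof}
Put $\omega=\im\zeta\ge h/d$, and let $Y=(R_{j_aj_b})$ be indexed by all absorbers. The identity $\im\bR=\bR^*(v+\omega\Gamma)\bR$ gives $\im Y\ge\omega Y^*Y$. Hence $S=I+2i\omega Y$ is a symmetric contraction. The resolvent identity gives $Y_J=Z_J+\zeta Z_JY_J$ for principal blocks. It follows that $J$ is simple if and only if $\|S_J\|<1$, and that then
\begin{equation}\label{cayley}
-Z_J^{-1}=i\omega(I+S_J)(I-S_J)^{-1}-\re\zeta .
\end{equation}
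In particular,
\begin{equation}\label{Saa}
S_{aa}=\frac{1-\bar\zeta g_a}{1-\zeta g_a},\qquad 1-|S_{aa}|^2=\frac{4\omega\im g_a}{|1-\zeta g_a|^2}.
\end{equation}
Define
\[
\tau(P,Q)=\|(I-S_PS_P^*)^{-1/2}S_{PQ}(I-S_Q^*S_Q)^{-1/2}\|.
\]
Symmetry follows by transposition.

(a) Since $S$ is a contraction, $\sum_{a\notin P}S_{aP}^*S_{aP}\le I-S_P^*S_P$. Normalizing and taking the trace gives $\sum_{a\notin P}(1-|S_{aa}|^2)\tau(a,P)^2\le|P|$. By \eqref{Saa}, $(1-|S_{aa}|^2)^{-1}\lesssim1$ for tame $a$.

(b) Write $S_J=S^0+S^1$, where $S^0=\bigoplus S_P$. Put $B=(I-S^{0*}S^0)^{1/2}$ and $B_*=(I-S^0S^{0*})^{1/2}$. For unit vectors $e,e'$ we have
\[
|\langle e',S^0e\rangle|\le1-\tfrac12\|Be\|\|B_*e'\|,\qquad |\langle e',S^1e\rangle|\le|J|\tau\|Be\|\|B_*e'\|.
\]
The first inequality follows from the singular value decomposition and $x\le1-\frac12(1-x^2)$. Therefore $\|S^0+yS^1\|<1$ for $|y|<1/(2|J|\tau)$. Formula \eqref{cayley} maps symmetric strict contractions holomorphically into $\HH_{|J|}$, and it maps $S^0$ to $\bigoplus Z_P$. Apply Lemma \ref{schwarz}(b).

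(c) Let $Z_{\{a,b\}}=\left(\begin{smallmatrix}\alpha&y\\y&\beta\end{smallmatrix}\right)$, $\rho=\rho(Z_{\{a,b\}})$ and $\Delta=(1-\zeta\alpha)(1-\zeta\beta)-\zeta^2y^2$. Then
\[
Y_{ab}=\frac y\Delta,\qquad g_a=\alpha+\frac{\zeta y^2}{1-\zeta\beta},\qquad 1-\zeta g_a=\frac\Delta{1-\zeta\beta},
\]
and symmetrically for $b$. Since $|1-\zeta g|\ge|\zeta|\im g$, we have $\im g_a\ge(1-\rho^2)\im\alpha$. By \eqref{Saa},
\[
\tau(a,b)=\frac{|y|\,|\Delta|}{2|1-\zeta\alpha||1-\zeta\beta|\sqrt{\im g_a\im g_b}}\le\frac{\rho(1+\rho^2)}{2(1-\rho^2)}\le\rho .
\]

(d) The functions $f_i$ are bounded by $O_d(1)$, are $O_d(1)$-Lipschitz, and are constant for $|g|\ge2M$. So they are $O_d(1)$-Lipschitz in the disc coordinate \eqref{Saa}, and hence for $\mathsf d$. Adding an edge or an absorber changes $S$, on the old absorbers, by a matrix of rank at most $2$ and norm at most $2$. The changes of the entries $S_{aa}$ therefore have absolute sum at most $4$.
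\end{proof}

\begin{lem}\label{taylor}
Let $r\le1/q$. Let $F$ be a function of symmetric $q\times q$ matrices with diagonal in $\Cp$, which is bounded by $B$ and holomorphic on $\{\rho<r\}$. Then
\[
F(Z)=F(\diag Z)+F_1(Z)+F_2(Z)+O\big(Bq^4r^{-3}\rho(Z)^3\big).
\]
Here $F_i$ is a sum of at most $q^{2i}$ monomials of degree $i$ in the $[ab]$. Their coefficients depend linearly on $F$ and have norms at most $2Br^{-i}$. If $F$ is real and pluriharmonic on $\{\rho<r\}$, the same holds with $\re(F_1+F_2)$.
\end{lem}
\begin{proof}
For a fixed diagonal, $\{\rho<r\}$ is a polydisc of radius $r$ in the variables $Z_{ab}/\sqrt{\im g_a\im g_b}$. Expand in the off-diagonal entries either $F$ or a holomorphic function with real part $F$. By Fourier integration, the homogeneous part of degree $i\ge1$ is at most $2B(\rho/r)^i$, and the coefficients have the stated norms. For $\rho\le r/2$ sum the geometric series. For $\rho>r/2$ bound $F(Z)$, $F(\diag Z)$, $F_1$ and $F_2$ separately.
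\end{proof}

\begin{lem}\label{stab}
Let $\ell\in\{0,1,2\}$. The operators $L_{\ell,\mu}$ on $\cA_\ell$ form a family of size $Cd^2$. If $L$ is one of them, or an average of them over measures in $\cU$, then $\|(I-L)^{-1}\|\le Cd$. For $\ell=0$ the inverse preserves real functions and holomorphic functions.
\end{lem}
\begin{proof}
We have $\im\Phi(g)\ge w^2|\Phi(g)|^2\im g/d$. So for $\|a\|\le1$ the random function inside the expectation defining $L_{\ell,\mu}a$ has norm at most $2$. It is harmonic in each point of the Poisson sample. Coupling the samples for $\mu$ and $\mu'$ point by point proves the first claim.

An average of the operators corresponds to a mixture $\Xi$ of the variables $\Xi_\mu$. Let $\Omega=\{\im\Xi\ge h/2\}$ and $m_i=\E(-1/\Xi)^i\,\mathbb I_\Omega$. By Lemma \ref{sum},
\[
\Pr(\Omega^c)\le e^{-cd},\qquad |m_i-s^i|\le h/4,\quad i=1,2 .
\]
Let $Q$ be the restriction of functions to $\mathbb D=\{g:\im(-1/g)>h/4\}$, with the same weighted norm. Note that $|g|\le M$ on $\mathbb D$. On $\Omega$, both $\Phi(g)$ and $-1/\Xi$ lie in $\mathbb D$ for every $g\in\Cp$. Hence $L=UQ+O(de^{-cd})$, where $U$ is given by the expectation over $\Omega$ and $\|U\|\le2d$. Since
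\[
(I-UQ)^{-1}=I+U(I-QU)^{-1}Q,
\]
it suffices to prove that $\|(I-QU)^{-1}\|\le C$.

Let $a$ have norm $1$ on $\mathbb D$, and put $\widetilde a(\xi)=(-1/\xi)^\ell a(-1/\xi)$. Then $|\widetilde a(\xi)|\le(\im\xi)^{-\ell/2}$ for $\im\xi>h/4$. So $\widetilde a$ and its first two derivatives are bounded by $C$ for $\im\xi\ge h/2$. Expand $\widetilde a(\Xi+w^2g/d)$ around $\Xi$, for $g\in\mathbb D$. This gives
\[
\|QU-\Pi\|\le C\,\E w^2\min\{1,|w|/\sqrt d\}=o(1),
\]
where $\Pi$ is the following operator of finite rank.

For $\ell=1,2$, $\Pi a$ is the constant $\beta\,\E\widetilde a(\Xi)\mathbb I_\Omega$, with the real number $\beta=\lambda\E(-w/\sqrt d)^\ell$. Thus $\|\Pi\|\le C|\beta|$, $\Pi^2=\beta m_\ell\Pi$, and $(I-\Pi)^{-1}=I+\Pi/(1-\beta m_\ell)$. For $\ell=1$ the number $\beta$ may be large, but $|1-\beta m_1|\ge|\beta|\im m_1\ge|\beta|h/2$. For $\ell=2$ we have $\beta=t$, and $|1-tm_2|\ge h$ by \eqref{gap}.

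For $\ell=0$,
\[
\Pi a(g)=tg\,\E\,\partial\widetilde a(\Xi)\mathbb I_\Omega+t\bar g\,\E\,\bar\partial\widetilde a(\Xi)\mathbb I_\Omega .
\]
This operator has norm at most $C$. Its range is spanned by the eigenfunctions $g$ and $\bar g$, with eigenvalues $tm_2$ and $t\overline{m_2}$.

In all cases $\|(I-\Pi)^{-1}\|\le C$, which proves the bound. For $\ell=0$ all the operators used preserve real functions and holomorphic functions, and so does the inverse.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ATV} M. Ab\'ert, A. Thom, B. Vir\'ag. Benjamini--Schramm convergence and pointwise convergence of the spectral measure. Preprint, 2013.
\bibitem{AB} A. Arras, C. Bordenave. Existence of absolutely continuous spectrum for Galton--Watson random trees. \emph{Comm. Math. Phys.} 403 (2023).
\bibitem{BL} C. Bordenave, M. Lelarge. Resolvent of large random graphs. \emph{Random Structures Algorithms} 37 (2010).
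\bibitem{BLS} C. Bordenave, M. Lelarge, J. Salez. The rank of diluted random graphs. \emph{Ann. Probab.} 39 (2011).
\bibitem{BCHHK} P. Bourgade, G. Cipolloni, J. Henheik, J. Huang, A. Knowles. Bulk universality for Erd\H os--R\'enyi graphs with diverging mean degree. arXiv:2612.28928.
\bibitem{CEGHR} A. Coja-Oghlan, A. Erg\"ur, P. Gao, S. Hetterich, M. Rolvien. The rank of sparse random matrices. \emph{Random Structures Algorithms} 62 (2023).
\bibitem{EKYY} L. Erd\H os, A. Knowles, H.-T. Yau, J. Yin. Spectral statistics of Erd\H os--R\'enyi graphs I: Local semicircle law. \emph{Ann. Probab.} 41 (2013).
\bibitem{FLM} U. Ferrari, C. Lucibello, F. Morone, G. Parisi, F. Ricci-Tersenghi, T. Rizzo. Finite size corrections to disordered systems on Erd\H os--R\'enyi random graphs. arXiv:1305.3187.
\bibitem{FL} S. Franz, M. Leone. Replica bounds for optimization problems and diluted spin systems. \emph{J. Stat. Phys.} 111 (2003).
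\bibitem{FHS} R. Froese, D. Hasler, W. Spitzer. Transfer matrices, hyperbolic geometry and absolutely continuous spectrum for some discrete Schr\"odinger operators on graphs. \emph{J. Funct. Anal.} 230 (2006).
\bibitem{FS} Y. Fyodorov, H.-J. Sommers. Statistics of resonance poles, phase shifts and time delays in quantum chaotic scattering. \emph{J. Math. Phys.} 38 (1997).
\bibitem{GNTT} F. G\"otze, A. Naumov, A. Tikhomirov, D. Timushev. On the local semicircular law for Wigner ensembles. arXiv:1602.03073.
\bibitem{GT0} F. G\"otze, A. Tikhomirov. Optimal bounds for convergence of expected spectral distributions to the semi-circular law. arXiv:1405.7820.
\bibitem{GT} F. G\"otze, A. Tikhomirov. Optimal bounds for convergence of expected spectral distributions to the semi-circular law for the $4+\epsilon$ moment ensemble. arXiv:1511.03692.
\bibitem{HK} J. Henheik, A. Knowles. Bernoulli flow for Erd\H os--R\'enyi graphs. arXiv:2609.15566.
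\bibitem{HMY} J. Huang, T. McKenzie, H.-T. Yau. Optimal eigenvalue rigidity of random regular graphs. arXiv:2405.12161.
\bibitem{KSV} O. Khorunzhy, M. Shcherbina, V. Vengerovsky. Eigenvalue distribution of large weighted random graphs. \emph{J. Math. Phys.} 45 (2004).
\bibitem{LP} G. Last, M. Penrose. \emph{Lectures on the Poisson Process.} Cambridge University Press, 2017.
\bibitem{MPL} F. L. Metz, G. Parisi, L. Leuzzi. Finite size correction to the spectrum of regular random graphs: an analytical solution. arXiv:1403.2582.
\bibitem{Salez} J. Salez. Every totally real algebraic integer is a tree eigenvalue. \emph{J. Combin. Theory Ser. B} 111 (2015).
\end{thebibliography}
\end{document}
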